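\documentclass[final]{siamltex}
\usepackage{amsmath,amssymb,algorithm,float}
\newfloat{procedure}{tbp}{lop}
\floatname{procedure}{Procedure}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tO}{\tilde O}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\lb}{{\rm lb}}
\newcommand{\ub}{{\rm ub}}
\newcommand{\hs}{\hat\sigma}

\title{A sketched level method for black-box linear programming
in $\tO(n^{7/3})$ arithmetic operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bundle-level methods with limited memory spend $O(n)$ operations per oracle
call, but their worst-case bounds for nonsmooth problems grow as a power of
$1/\epsilon$. Cutting plane methods depend only logarithmically on
$1/\epsilon$, but the fastest ones spend $n^2$ operations per call and $n^3$ in
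total. We combine the two advantages for piecewise linear problems. We present a
randomized level method that solves a linear program in $n$ variables, given by
a separation oracle and an interior ball, with $\tO(n^{4/3})$ oracle calls and
$\tO(n^{7/3}+n^{\omega})$ arithmetic operations. Here $\omega$ is the matrix
multiplication exponent. The accuracy, the conditioning and the number of
constraints enter only through powers of logarithms. The same bounds hold for
minimizing a piecewise linear convex function through its first-order oracle.
With the recent bound $\omega\le 9/4$, the operation count is $\tO(n^{7/3})$,
which is the order of the cost of writing down that many queries.
\end{abstract}

\section{Introduction}
Let $\cS$ be a set of at most $M$ affine functions on $\R^n$ and let
$f(x)=\langle c,x\rangle$ with $c\neq0$. We consider the problem
\begin{equation}\label{prob}
f^*:=\min_{x\in K}f(x),\qquad K:=\{x\in\R^n: s(x)\ge0\ \ \forall s\in\cS\}.
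\end{equation}
The bound $M$ is known, but the set $\cS$ is not. Given $x$, a separation oracle
either confirms that $x\in K$ or returns some $s\in\cS$ with $s(x)<0$. Its choice
may be adversarial. We assume that $\|c\|_1\le1$, that $\cS$ contains the $2n$
functions $1\pm x_i$, and that a point $x_0$ with
$x_0+[-\frac14,\frac14]^n\subseteq K$ is known. This is only a normal form.
Section~\ref{secExt} reduces to it both the minimization of a piecewise linear
convex function over a box and linear programming over a polytope with a known,
arbitrarily small, interior ball.

We count oracle calls and, separately, the operations of a real RAM that can take
square roots and draw uniform and Gaussian numbers. We let $\omega>2$ be any
exponent such that $n\times n$ matrices can be multiplied in $O(n^\omega)$
operations. The notation $\tO$ hides a fixed power of $\log(nM/\epsilon)$. We
write $\|\cdot\|$ for the Euclidean or spectral norm, and
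$\|u\|_A^2=u^TAu$.

Our goal is a level method whose work per oracle call is nearly linear in $n$ and
whose complexity is polylogarithmic in $1/\epsilon$, with no polynomial
dependence on any condition number. We first recall what is known.

\subsection{Cutting plane and bundle-level methods}
The level method of Lemar\'echal, Nemirovskii and Nesterov \cite{LNN} stabilizes
Kelley's method \cite{Kelley} by projecting onto level sets of the cutting plane
model. Ben-Tal and Nemirovski \cite{BN} limited its memory, and Lan \cite{Lan}
made it optimal, in large dimension, for all degrees of H\"older smoothness. Chen,
Lan, Ouyang and Zhang \cite{CLOZ} reduced each iteration to one small subproblem,
so that its cost is linear in $n$. In their least squares experiments the
resulting method competes with a direct linear solver. For nonsmooth problems,
however, the guarantee of these methods is $O(1/\epsilon^2)$ calls.

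A logarithmic dependence on $1/\epsilon$ is obtained by changing the metric. The
methods of inscribed ellipsoids \cite{TKE} and volumetric centers \cite{Vaidya}
need $\tO(n)$ calls, which is optimal for general convex problems \cite{NY}. Lee,
Sidford and Wong \cite{LSW} lowered the arithmetic cost to $\tO(n^3)$. Jiang, Lee,
Song and Wong \cite{JLSW} obtained $O(n^3\log\kappa)$, where $\kappa$ is $n$ times
the ratio of the outer radius to the accuracy, and conjectured that this is
optimal for convex feasibility. Their bound is still the benchmark for linear
programs in the oracle model \cite{DVZ}.

\subsection{Fast linear algebra and rescaling methods}
Explicitly given linear programs can be solved faster. Cohen, Lee and Song
\cite{CLS} used sampling and delayed updates to break the $n^{5/2}$ barrier for
programs with $O(n)$ constraints; see also \cite{LSZ}. A recent preprint
\cite{Truly} reaches essentially $n^\omega$ for every value of $\omega$. These
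methods read all constraints in advance. As explained in \cite{JLSW}, the obstacle
in the oracle model is that each new constraint must change the metric at once,
and one product with that metric costs $n^2$.

Rescaled perceptron methods \cite{DV,HR} alternate cheap iterations with changes
of metric, and \cite{DHHW} gives a related dual ascent for the oracle model. They
do not improve on the cubic bound.

\subsection{Contribution of this paper}
We introduce the sketched level (SL) method and prove the following result.

\begin{theorem}\label{main}
For $\epsilon\in(0,\frac12)$, the SL method returns with probability at least
$9/10$ a point $x\in K$ with $f(x)-f^*\le\epsilon$. It makes $\tO(n^{4/3})$ oracle
calls and $\tO(n^{7/3}+n^\omega)$ arithmetic operations.
\end{theorem}

Every $\omega>9/4$ is now known to be admissible \cite{OpenAI,Pass}, so the
operation count is $\tO(n^{7/3})$. The bound is subcubic for any fixed $\omega<3$
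when $\log (M/\epsilon)=n^{o(1)}$. We know of no published subcubic bound for this
problem. The proof rests on three ideas.

Firstly, the full metric is recomputed only once per phase. Each phase starts from
an ellipsoid inside $K$ and an $\ell_1$ bound on the distance to a solution. The
dual multipliers of the phase restore both for the next phase.

Secondly, the $\ell_1$ bound shows that only $\tO(n^{2/3})$ coordinates of the
solution can exceed $n^{1/3}$. We treat the large coordinates with an inscribed
ellipsoid potential of that dimension, and the others with perceptron steps.

Thirdly, the perceptron iterate is never computed. It is sampled over dyadic
blocks of time, at a cost proportional to the squared displacement of each block.
A slight damping at the end of each block turns that squared displacement into
dual progress, so the sampling pays for itself.

Several ingredients are borrowed. The division into gap reduction phases follows
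\cite{Lan,CLOZ}. The potential is a regularized dual of the inscribed ellipsoid
problem \cite{TKE}, and we evaluate it by the Lewis weight iteration of \cite{CP}.
Random probes were used for rescaling in \cite{DV}, and sampled perceptron steps
in \cite{CHW}. Sampled iterates and delayed low-rank updates come from
\cite{CLS,LSZ}, online row sampling from \cite{CMP}, and dyadic trees of random
sketches for online linear algebra from \cite{SY}.

The result has limits. It uses more than the optimal $\tO(n)$ calls, and it stays
a factor $n^{1/12}$ above the current cost of matrix multiplication. It needs a
finite constraint set and an interior point, so it does not settle the conjecture
of \cite{JLSW} for arbitrary convex sets. The logarithmic powers are large, and we
make no claim about practical performance.

\subsection{Organization of the paper}
Section~\ref{secFrame} reduces Theorem~\ref{main} to the analysis of one phase.
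Section~\ref{secGap} presents the gap reduction procedure, analyzes it, and shows
how to solve its subproblems. Section~\ref{secExt} treats piecewise linear
functions and general polytopes.

\section{Solving linear programs through a sequence of frames}\label{secFrame}
Let $\Lambda=\lceil C_0\log(nM/\epsilon)\rceil$, where $C_0$ is a large absolute
constant. The constants in $O(\cdot)$, and the positive constants $c_1,c_2,\ldots$,
do not depend on $C_0$, so one factor $\Lambda$ absorbs any of them. We set
\begin{equation}\label{par}
B=n\Lambda^{13},\quad t=B^{1/3}\Lambda^6,\quad W=\frac{t^2}{\Lambda^3},\quad
N=\frac{t^2}{\Lambda^7},\quad Z=\frac{t^2}{\Lambda^9},\quad \alpha=\frac1{4\Lambda},
\end{equation}
and ignore rounding to integers. Note that $tB=Z^2=\tO(n^{4/3})$.

An event holds \emph{with high probability} (w.h.p.) if, given the past, it fails
with probability at most $e^{-c_1\Lambda}$. The method involves
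$(n\Lambda)^{O(1)}$ such events. They therefore all hold with probability at least
$0.95$, and we argue as if they do.

Fix a solution $x^*$ of \eqref{prob}. A \emph{frame} consists of a point $\bar x$
and functions $s_1,\ldots,s_m$, each a positive multiple of a member of $\cS$. The
matrix $Y$ with rows $\nabla s_i^T$ must have rank $n$. With $V:=(Y^TY)^{-1}Y^T$,
we require
\begin{gather}
s(\bar x)\ge\|V^T\nabla s\|\quad\forall s\in\cS,\label{F1}\\
\textstyle\sum_i s_i(\bar x)\le B,\qquad \sum_i s_i(x^*)\le B.\label{F2}
\end{gather}
Condition \eqref{F1} says that the ellipsoid $\{\bar x+Vy:\|y\|\le1\}$ lies in $K$.
Condition \eqref{F2} gives $\|Y(x^*-\bar x)\|_1\le2B$. The point $x_0$ and the
functions $4(1\pm x_i)$ form a frame, since then $Y^TY=32I$ and
$s(x_0)\ge\|\nabla s\|_1/4$.

Section~\ref{secGap} constructs a procedure $\mathcal G_{SL}$ with the following
properties.

\begin{proposition}\label{phase}
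Given a frame with $m\le B$ and a number $\lb<\ub:=f(\bar x)$, procedure
$\mathcal G_{SL}$ makes $\tO(n^{4/3})$ calls and $\tO(n^{7/3}+n^\omega)$
operations, and then either aborts or returns an output.
\begin{itemize}
\item[a)] If $f^*\le(\ub+\lb)/2$, then w.h.p.\ it does not abort.
\item[b)] Except with probability $O(\Lambda^{-2})$, an output is a frame with at
most $m+n\Lambda^8$ functions, whose point $x^+$ satisfies
$f(x^+)\le\ell:=\ub-(\ub-\lb)/16$.
\end{itemize}
\end{proposition}

\begin{algorithm}[h]
\caption{The sketched level (SL) method}
\begin{enumerate}
\item[0.] Start from the initial frame above and set $\lb=-1$.
\item[1.] If $f(\bar x)-\lb\le\epsilon$, terminate and output $\bar x$.
\item[2.] Call $\mathcal G_{SL}$. If it aborts, replace $\lb$ by
$(f(\bar x)+\lb)/2$. Otherwise replace the frame by its output. Go to step 1.
\end{enumerate}
\end{algorithm}

{\em Proof of Theorem~\ref{main}.}
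Each phase multiplies the gap by at most $15/16$, so there are at most $\Lambda$
phases. Hence $m\le2n+n\Lambda^9\le B$ throughout. By part a), $\lb$ remains a
lower bound on $f^*$. By part b), all frames are valid except with total
probability $O(1/\Lambda)$. The cost bounds follow by summing over the phases.
\endproof

\section{The SL gap reduction procedure}\label{secGap}
We begin with three tools. We then define the cuts and the dual potential,
describe and analyze the procedure, and finally bound the cost of its subproblems.

\subsection{Sketching and damping}
The first tool is the restricted isometry property of Gaussian matrices; see,
e.g., \cite{BDDW}.

\begin{lemma}\label{rip}
Fix at most $2M$ vectors, an integer $r\ge1$ and $\zeta\in(0,\frac12]$. Let $S$
have $d\ge r\Lambda/\zeta^2$ columns and independent $N(0,1/d)$ entries. Then
w.h.p.\ $e^{-\zeta}\|u\|^2\le\|S^Tu\|^2\le e^{\zeta}\|u\|^2$ for every $u$ in the
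span of any $r$ of the vectors.
\end{lemma}

\begin{proof}
On one subspace of dimension $r$ the claim fails with probability at most
$\exp(O(r)-c_2\zeta^2d)$. There are at most $(2M)^r$ subspaces.
\end{proof}

The second tool approximates $UU^T\theta$ at a cost governed by $\|U^T\theta\|^2$
rather than by the size of $U$. It uses the random rotation of \cite{AC}.

\begin{lemma}\label{sample}
Let $U\in\R^{n\times p}$ with $p=\tO(n)$, and let $\mathcal A\subset\R^n$ have at
most $2M$ elements. After $\tO(np)$ operations of preprocessing, which do not use
$\mathcal A$, each request of the following kind can be served w.h.p.

A request consists of a vector $\theta=\sum_j\beta_ja_j$ with $a_j\in\mathcal A$,
and a number $\kappa\ge\max\{1,\sum_j|\beta_j|\|U^Ta_j\|\}$. In
$\tO(n(\kappa+\|U^T\theta\|^2))$ operations we obtain an estimate of
$\kappa+\|U^T\theta\|^2$ within a factor $2$, and vectors $y$ and $Uy$ with
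\[
\|y-U^T\theta\|_\infty\le\Lambda^{-2},\qquad
|\langle U^Ta,y-U^T\theta\rangle|\le\Lambda^{-2}\|U^Ta\|\quad\forall a\in\mathcal A.
\]
Requests may depend on all earlier random choices.
\end{lemma}

\begin{proof}
Pad $U$ with zero columns so that $p$ is a power of two. Compute $UR$, where $R$
is a diagonal matrix of random signs times the orthogonal Hadamard matrix. By
Hoeffding's inequality, w.h.p.\ every vector $u=R^TU^Ta$ with $a\in\mathcal A$
satisfies $\|u\|_\infty\le\sqrt{\Lambda/p}\,\|u\|$. So does every $u=R^Te_i$.
Hence $\vartheta:=R^TU^T\theta$ satisfies
$\|\vartheta\|_\infty\le\kappa\sqrt{\Lambda/p}$. One entry of $\vartheta$ costs
$O(n)$ operations.

For a fresh uniform index $i$, the variable $p\vartheta_i^2$ has mean
$\|\vartheta\|^2$ and lies in $[0,\Lambda\kappa^2]$. By Chernoff's bound, $\kappa$
plus the average of $\Lambda^3\kappa$ samples is an estimate $\hat\kappa$ as
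required. Next let $\hat\vartheta$ be the average of $\Lambda^6\hat\kappa$ fresh
samples of $p\vartheta_ie_i$. For each $u$ above, $pu_i\vartheta_i$ has mean
$\langle u,\vartheta\rangle$, second moment at most
$\Lambda\|u\|^2\|\vartheta\|^2$, and absolute value at most $\Lambda\kappa\|u\|$.
Bernstein's inequality and a union bound give
$|\langle u,\hat\vartheta-\vartheta\rangle|\le\Lambda^{-2}\|u\|$ for all these $u$.
Return $y=R\hat\vartheta$ and $Uy=(UR)\hat\vartheta$.
\end{proof}

The third tool is a way of running an ascent method. A \emph{damped process}
obtains $\xi_k$ from $\xi_{k-1}$ as follows. It first makes a step. Then, for
$i=0,1,\ldots$ as long as $2^i$ divides $k$, it replaces the current point $\xi$ by
$(1-\alpha)\xi+\alpha\xi_{k-2^i}$. This replacement \emph{closes the block}
$b=(k-2^i,k]$. The \emph{increment} $\Delta_b\xi$ is the new point minus
$\xi_{k-2^i}$.

We always have $k<2^{\Lambda-1}$. The binary expansion of $k$ splits $(0,k]$ into
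at most $\Lambda$ blocks, each the largest one closed at its time. We call them the
\emph{current blocks}. Their increments sum to $\xi_k-\xi_0$.

\begin{lemma}\label{damp}
Suppose that step $j$ increases a quantity $\Phi$ by at least $\gamma_j-\gamma_j'$,
and that closing $b$ yields a value at least
$(1-\alpha)\Phi(\xi)+\alpha\Phi(\xi_{k-2^i})+\gamma_b$, where
$\gamma_j,\gamma_j',\gamma_b\ge0$. Then
\[
\textstyle\Phi(\xi_k)-\Phi(\xi_0)\ge\frac12\sum_j\gamma_j+\frac12\sum_b\gamma_b-\sum_j\gamma_j'.
\]
Moreover, $\xi_k-\xi_0$ and each increment are combinations of the steps they
contain, with coefficients in $[\frac12,1]$.
\end{lemma}

\begin{proof}
The increase of $\Phi$ over a block is at least $\gamma_b$ plus $1-\alpha$ times
the total increase over its two halves, or over its single step. The increments
satisfy the same recursion with equality and without $\gamma_b$. Unrolling it
multiplies each term by at least $(1-\alpha)^\Lambda\ge\frac12$.
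\end{proof}

\subsection{Cuts and probes}
From now on we fix a frame and the level $\ell$. The \emph{cuts} are the
nonconstant functions among the members of $\cS$ and the two known functions
$\ell-f$ and $2B-\sum_is_i$. We denote cuts by $\sigma$ and their gradients by $a$,
with matching subscripts, and we write $\hs:=\sigma-\frac18$.

Using Lemma~\ref{rip} once with $r=1$, we scale each cut so that
$\frac12\le\|V^Ta\|\le1$. This costs $\tO(n)$ whenever a cut is returned. The scaled
cuts form a fixed set of at most $2M$ functions, and all later sketches are drawn
independently of it. If $x$ satisfies all cuts, then \eqref{F2} gives
\begin{equation}\label{l1}
\|Y(x-\bar x)\|_1\le3B.
\end{equation}

\begin{lemma}\label{mid}
If $f^*\le(\ub+\lb)/2$, then $x^c:=(\bar x+x^*)/2$ satisfies $\hs(x^c)\ge0$ for all
cuts.
\end{lemma}

\begin{proof}
It suffices to show that each cut, before scaling, is at least $\frac38\|V^Ta\|$ at
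$x^c$. For members of $\cS$ this follows from \eqref{F1}. Next, \eqref{F1} gives
$\ub-f^*\ge\|V^Tc\|$, and $\ub-\ell\le(\ub-f^*)/8$, so
$\ell-f(x^c)\ge\frac38\|V^Tc\|$. Finally $2B-\sum_is_i(x^c)\ge B\ge\sqrt m$, while
$\|V^TY^T\mathbf 1\|\le\sqrt m$ because $V^TY^T$ is an orthogonal projector.
\end{proof}

To build the next frame we keep a matrix $G$, initially $G_0:=\Lambda^{-4}Y^TY$.
To \emph{insert} a cut is to add $\Lambda^{-5}aa^T$ to $G$. We store $G$ only
through a sketch.

\begin{lemma}\label{probe}
Under at most $n\Lambda^7$ insertions, we can maintain a matrix $F$ with
$q=8\Lambda^3$ columns such that w.h.p.\
$\frac12\|a\|_{G^{-1}}^2\le\|F^Ta\|^2\le2\|a\|^2_{G^{-1}}$ for all cuts. The total
cost is $\tO(n^\omega)$.
\end{lemma}

\begin{proof}
Let $G_{(i)}$ be the value of $G$ when the number of insertions was last a multiple
of $2^i$. Let $i_0$ be least with $2^{i_0}>n\Lambda^7$. For $i\le i_0$ we keep a
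matrix $F_i$ such that $\|F_i^T\theta\|^2$ approximates
$\|\theta\|^2_{G_{(i)}^{-1}}$ within a factor $e^{(i_0-i)/(2\Lambda)}$, for all
$\theta$ in the span of any $2^{i+1}$ cut gradients. We take $F_{i_0}=\Lambda^2V$
and $F=F_0$.

When the number of insertions is a multiple of $2^i$, we recompute $F_i$ from
$F_{i+1}$, in order of decreasing $i$. Let the columns of $A$ be the at most $2^i$
gradients that are in $G_{(i)}$ but not in $G_{(i+1)}$. Let $CC^T$ be the Cholesky
factorization of $I+\Lambda^{-5}F_{i+1}^TAA^TF_{i+1}$ and put $F'=F_{i+1}C^{-T}$.
By the Woodbury identity,
\[
\|F'^T\theta\|^2=\min_y\|F_{i+1}^T(\theta-Ay)\|^2+\Lambda^5\|y\|^2 .
\]
The same formula expresses $\|\theta\|^2_{G_{(i)}^{-1}}$ through the norm of
$G_{(i+1)}^{-1}$. Each $\theta-Ay$ involves at most $2^{i+2}$ cuts, so $F'$ inherits
the accuracy of $F_{i+1}$. Let $F_i$ be $F'$ times a fresh Gaussian matrix with
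$2^{i+3}\Lambda^3$ columns, and apply Lemma~\ref{rip} with $\zeta=1/(2\Lambda)$.
One recomputation costs $\tO(n2^{i(\omega-1)})$, and there are $\tO(n/2^i)$ of them.
\end{proof}

To \emph{test} a point $x$, we check the two known cuts at $x$ and then call the
oracle at the $2q$ points $x\pm Fe_j$. If no cut is violated, $x$ is
\emph{accepted}. In that case $x$ satisfies all cuts, and
\begin{equation}\label{acc}
s(x)\ge\|F^T\nabla s\|_\infty\ge\|\nabla s\|_{G^{-1}}/\sqrt{2q}\qquad\forall s\in\cS.
\end{equation}
Otherwise the test returns a cut with
\begin{equation}\label{rej}
\sigma(x)\le\sqrt2\,\|a\|_{G^{-1}}\le2\Lambda^2 .
\end{equation}

Some iterations of the procedure will be called \emph{wide}. They have
$\sigma(x)>\frac1{16}$, so their cuts come from $\cS$. Each such cut is inserted
with probability $\pi:=1/(t\Lambda^3)$, and there are no other insertions. By
\eqref{rej}, an insertion raises $\log\det G$ by at least $\Lambda^{-5}/1024$. After
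$k$ insertions, $G\preceq(1+k)G_0$. Hence there are fewer than $n\Lambda^7$
insertions, and by Chernoff's bound, w.h.p.\ the number $T_w$ of wide iterations
satisfies
\begin{equation}\label{wide}
T_w\le2n\Lambda^7/\pi,\qquad\text{so that}\qquad \Lambda^2T_w\le tB.
\end{equation}

\subsection{The dual potential}
A \emph{state} consists of multipliers $\lambda_k\ge0$ on some cuts $\sigma_k$, a
bundle $\cB$ of further cuts with multipliers $\mu_j>0$, and thresholds
$t_1,\ldots,t_m$. When two states are averaged, absent multipliers count as zero.
We put
\[
\textstyle\theta:=\sum_k\lambda_ka_k+\sum_{j\in\cB}\mu_ja_j,\qquad v:=V^T\theta .
\]
The procedure stores $\theta$, but not $v$ or the individual $\lambda_k$. It also
keeps a growing set $J\subseteq\{1,\ldots,m\}$ of large coordinates, and it
maintains
\begin{equation}\label{inv}
t_i=t,\ \ |v_i|\le\tfrac34t\quad(i\notin J),\qquad
|v_i|+t/Z\le t_i\le2t\quad(i\in J).
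\end{equation}

Draw $S\in\R^{m\times d}$, $d=8N\Lambda$, as in Lemma~\ref{rip} for the vectors
$V^Ta$, with $r=2N$ and $\zeta=\frac12$. Let $E$ be the matrix whose
$p:=2|J|+d$ columns are the vectors $\pm Ve_i$, $i\in J$, labeled $(i,\pm)$, and the
columns of $VS$. Let $P$ be the projector of $\R^p$ onto the last $d$ coordinates.
On the index set $\cI:=\cB\cup(J\times\{+,-\})$ define
\[
u_j=E^Ta_j,\ \ \phi_j=W\quad(j\in\cB),\qquad
u_j=e_j,\ \ \phi_j=0,\ \ \mu_j=t_i\mp v_i\quad(j=(i,\pm)).
\]
Let $X^\circ$ be diagonal, with entries $(W/t)^2$ at the labels $(i,\pm)$ and $W$
elsewhere. For $p\times p$ matrices $X\succ0$ set
\[
\cL(X):=\sum_{j\in\cI}\mu_j\sqrt{u_j^TXu_j+\phi_j}+\frac12\tr P(X-X^\circ)
-\frac W2\log\frac{\det X}{\det X^\circ}-W|J|,
\]
and $L:=\min_X\cL(X)$. The potential is
\[
\Phi:=-\sum_k\lambda_k\hs_k(\bar x)-\sum_{j\in\cB}\mu_j\big(\hs_j(\bar x)+3\sqrt W\big)
-\frac12\|v\|^2+L .
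\]
It vanishes at the initial state, which has no multipliers and $J=\emptyset$. The
term $L$ acts as a barrier for the constraints $|v_i|\le t_i$. For positive definite
$H,H'$ we write $\chi(H,H'):=\sum_i(\beta_i-1-\log\beta_i)$, where the $\beta_i^2$
are the eigenvalues of $H'^{-1}H$ and $\beta_i>0$.

\begin{lemma}\label{pot}
Assume \eqref{inv}. The system
\begin{equation}\label{lewis}
H=P+\sum_{j\in\cI}\frac{\mu_j}{w_j}u_ju_j^T,\qquad w_j^2=W\|u_j\|_{H^{-1}}^2+\phi_j
\end{equation}
has a unique solution with $w>0$, and the following statements hold.
\begin{itemize}
\item[a)] $L=\cL(WH^{-1})$, and $\cL(X)\ge L+W\chi(H,WX^{-1})$ for all $X\succ0$.
\item[b)] Let $\mu'\ge0$ be other weights, possibly on additional indices, for which
$w_j$ is also defined by \eqref{lewis}. If
$\Xi:=H^{-1/2}\big(\sum_j(\mu_j'-\mu_j)u_ju_j^T/w_j\big)H^{-1/2}$ has norm at most
$\frac12$, then the corresponding minimum satisfies
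$L'\ge L+\sum_j(\mu_j'-\mu_j)w_j-W\|\Xi\|_F^2$.
\item[c)] Let $\cL'$ belong to the same state and a set $J'\supseteq J$. Then
$\cL'(X)\ge L+W\chi(H,(WX^{-1})_J)$, where $(\cdot)_J$ deletes the rows and columns
labeled by $J'\setminus J$.
\item[d)] If $x$ satisfies all cuts, then
\[
\textstyle\Phi-3W|J|\le6tB-\sum_k\lambda_k\hs_k(x)-\sum_{j\in\cB}\mu_j(\hs_j(x)+\sqrt W).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Consider the map that sends $w$ to $H$ and then to a new $w$ by \eqref{lewis}. If
$w'\le\gamma w$ with $\gamma\ge1$, then $H(w')\succeq H(w)/\gamma$, so the images
have ratio at most $\sqrt\gamma$. The map therefore halves the distance
$\max_j|\log(w_j'/w_j)|$, and it has a unique fixed point.

For a) and b), change coordinates so that $H=WI$. Then $P$ is still positive
semidefinite, and $w_j^2=\|u_j\|^2+\phi_j$. Write $X=R^2$ with $R\succ0$. We have
\[
\sqrt{\|Ru_j\|^2+\phi_j}\ge\frac{u_j^TRu_j+\phi_j}{w_j},\qquad
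\tfrac12\tr PR^2\ge\tr PR-\tfrac12\tr P,
\]
with equality at $R=I$. Hence the function $\cL_{\mu'}$ with weights $\mu'$ satisfies
\[
\cL_{\mu'}(X)-\cL_{\mu'}(I)\ge W\big[\tr(I+\Xi)(R-I)-\log\det R\big].
\]
For $\mu'=\mu$ this is a). In general the bracket is at least
$\log\det(I+\Xi)-\tr\Xi\ge-\|\Xi\|_F^2$, and
$\cL_{\mu'}(I)=L+\sum_j(\mu'_j-\mu_j)w_j$. This gives b).

For c), let $X_0:=((X^{-1})_J)^{-1}$, which is a Schur complement in $X$. Then
$X\succeq X_0\oplus0$ and $\det X\le\det X_0\prod_jX_{jj}$, with the product over the
new labels. For each new label, minimizing over $X_{jj}$ gives
\[
\mu_j\sqrt{X_{jj}}-W\log(t\sqrt{X_{jj}}/W)\ge W+W\log(\mu_j/t).
\]
By \eqref{inv}, $\mu_{(i,+)}\mu_{(i,-)}\ge\frac7{16}t^2$. So each new pair contributes
at least $W$, which pays for the term $-W|J|$. Thus $\cL'(X)\ge\cL(X_0)$, and a)
applies.

For d), we have $u_j^TX^\circ u_j\le2W^2/t^2+2W\le3W$ for $j\in\cB$, and
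$\mu_{(i,+)}+\mu_{(i,-)}\le4t$. Hence
$L\le\cL(X^\circ)\le2\sqrt W\sum_{\cB}\mu_j+3W|J|$. Since $VY=I$, replacing $\bar x$
by $x$ in the linear terms of $\Phi$ is compensated by the term
$\langle v,Y(x-\bar x)\rangle$. This is at most $6tB$ by \eqref{l1} and \eqref{inv}.
\end{proof}

\subsection{The procedure and its analysis}
The procedure is a damped process on states, whose steps we call \emph{rounds}. Each
round is in turn a damped process of perceptron iterations with step size
$\eta:=10^{-6}$. A round starts from the solution $(w,H)$ of \eqref{lewis}, a point
$z$ and a matrix $U\in\R^{n\times p}$ such that
\begin{equation}\label{data}
\begin{gathered}
|\sigma(z)-\sigma(\bar x+Vv)|\le1/\Lambda\ \text{ for all cuts},\\
20EH^{-1}E^T\preceq UU^T\preceq80EH^{-1}E^T .
\end{gathered}
\end{equation}

\begin{procedure}[h]
\caption{\label{round}One round}
\begin{enumerate}
\item[0.] Let $h_j=\hs_j(z)+3\sqrt W-w_j$ for $j\in\cB$, and $h_j=-w_j$ for the other
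$j\in\cI$. Set
\[
\textstyle x^b=z-EH^{-1}\sum_{j\in\cI}(\mu_jh_j/w_j)u_j .
\]
Start a damped process on new multipliers $\lambda^+=0$, and write
$\theta^+=\sum_k\lambda_k^+a_k$.
\item[1.] Let $x$ be $x^b$ plus the vectors $Uy$ stored for the current blocks. Test
$x$. If it is accepted, set $x^+=x$ and go to step 4.
\item[2.] Let $\sigma$ be the returned cut. Estimate $\|U^Ta\|$ by Lemma~\ref{rip},
with $r=1$, $\zeta=\frac12$ and one Gaussian matrix per round. If the estimate exceeds
$150$, call the cut \emph{steep}, name it $\sigma_0$, and go to step 4.
\item[3.] Otherwise the iteration is \emph{ordinary}. If $\sigma(x)>\frac1{16}$, it is
also wide, and $\sigma$ is inserted with probability $\pi$. Give $\sigma$ a new
multiplier $\eta$ and close the blocks that are due. For the largest one, $b$, submit
$\Delta_b\theta^+$ to Lemma~\ref{sample} with $\kappa=|b|$, and store $Uy$. If the
estimate returned is below $4N$ and the round has had fewer than $N$ ordinary
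iterations, go to step 1.
\item[4.] If a steep cut was found, let $u_0=E^Ta_0$ and
$\mu_0=\sqrt W/(50\|u_0\|_{H^{-1}})$. Otherwise let $\mu_0=0$. Set
\[
r=E^T(\theta^++\mu_0a_0),\qquad \delta_j=\langle u_j,H^{-1}r\rangle/w_j\quad(j\in\cI).
\]
Multiply $\mu_j$ by $1-\delta_j$ for $j\in\cB$. Add the multipliers $\lambda^+$ to the
state, and add the steep cut, if any, to $\cB$ with multiplier $\mu_0$. Increase $t_i$
by $t/Z$ for $i\in J$.
\end{enumerate}
\end{procedure}

\begin{procedure}[h]
\caption{\label{gap}The SL gap reduction procedure $\mathcal G_{SL}$}
\begin{enumerate}
\item[0.] Compute $V$, $VS$ and $F$. Start from the initial state, with $z=\bar x$,
$H=I$ and $U=\sqrt{40}\,VS$. Let $\tau$ count the rounds and $T$ the ordinary
iterations.
\item[1.] Perform a round and close the blocks of rounds that are due. For the largest
one, $b$, submit $\Delta_b\theta$ to Lemma~\ref{sample}, with the matrix $V$ and
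$\kappa=W|b|$.
\item[2.] Let $\tilde v$ be the sum of the vectors $y$ for the current blocks of rounds,
and set $z=\bar x+V\tilde v$. Add to $J$ every $i$ with $|\tilde v_i|\ge t/2$.
\item[3.] If the round accepted a point $x^+$, select each wide iteration independently
with probability $\pi$, using fresh coins. Output $x^+$, the functions
$s_1/4,\ldots,s_m/4$, and the cuts of the selected iterations.
\item[4.] Abort if $\tau\ge Z$, $|J|>Z$, $\sum_{\cB}\mu_j>Z\sqrt W$ or $T>\Lambda tB$.
Otherwise compute $w,H,U$ as in Subsection~\ref{secSub} and go to step 1.
\end{enumerate}
The procedure also aborts if its operation count exceeds the bound in
Lemma~\ref{cost}.
\end{procedure}

There are at most $\Lambda$ current blocks, so the errors of Lemma~\ref{sample} add up
to at most $1/\Lambda$. This gives the first line of \eqref{data} and
$\|\tilde v-v\|_\infty\le1/\Lambda$. Likewise, in step 1 of Procedure~\ref{round},
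\begin{equation}\label{noise}
|\sigma(x)-\sigma(x^b+UU^T\theta^+)|\le\|U^Ta\|/\Lambda\quad\text{for all cuts}.
\end{equation}
Ordinary cuts have $\|U^Ta\|\le200$, so $\kappa=|b|$ is admissible in step 3. By
\eqref{data}, a steep cut has $\|u_0\|_{H^{-1}}\ge12$. The next lemma shows that every
way of ending a round, other than acceptance, yields progress.

\begin{lemma}\label{one}
Consider a round that starts with \eqref{inv}, \eqref{data}, $|\cB|<Z$ and
$\sum_\cB\mu_j\le Z\sqrt W$. Suppose that it has $k$ ordinary iterations, of which $k_w$
are wide.
\begin{itemize}
\item[a)] The round changes $v$ by at most $\sqrt W$ in norm, and the multipliers of the
cuts by at most $W$ in $\ell_1$ norm. Afterwards $|v_i|+t/Z\le t_i$ for $i\in J$.
\item[b)] It increases $\Phi$ by at least
\begin{equation}\label{gain}
\frac{\eta k}{64}+\frac\alpha4\sum_b\|U^T\Delta_b\theta^+\|^2
+\frac W{200}\mathbf 1_{\{\mu_0>0\}}-\Lambda^2k_w-Z-1 .
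\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
We first analyze the iterations. Let
\[
\textstyle\Psi:=-\sum_k\lambda_k^+(\hs_k(x^b)+1/\Lambda)-\frac12\|U^T\theta^+\|^2 .
\]
By \eqref{noise}, an ordinary iteration increases $\Psi$ by at least
\[
\eta\big(\tfrac18-\sigma(x)-201/\Lambda\big)-\tfrac12(200\eta)^2 .
\]
This is at least $\eta/32$ if the iteration is not wide, and at least
$\eta/32-\Lambda^2$ in any case, by \eqref{rej}. As $\Psi$ is quadratic, closing a block
gains at least $\gamma_b=\frac\alpha2\|U^T\Delta_b\theta^+\|^2$. Lemma~\ref{damp} gives
\begin{equation}\label{psi}
\textstyle\Psi\ge\eta k/64+\frac\alpha4\sum_b\|U^T\Delta_b\theta^+\|^2-\Lambda^2k_w .
\end{equation}
A block whose estimate is below $4N$ has $\|U^T\Delta_b\theta^+\|^2\le8N$. Before the
last step, each value of $\theta^+$ is a sum of at most $\Lambda$ such increments, and
damping only takes convex combinations. Hence
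\begin{equation}\label{small}
\|U^T\theta^+\|\le\Lambda\sqrt{8N}+1=O(\sqrt W/\Lambda).
\end{equation}

We now turn to step 4. Let $\rho=\|r\|_{H^{-1}}$, $\rho_1=\|E^T\theta^+\|_{H^{-1}}$ and
$\rho_0=\mu_0\|u_0\|_{H^{-1}}\le\sqrt W/50$. Then $\rho\le\rho_0+\rho_1\le\sqrt W/25$.
From \eqref{lewis} we obtain
\begin{equation}\label{bal}
\sum_{j\in\cI}\mu_j\delta_ju_j=r-PH^{-1}r,\qquad
\sum_{j\in\cI}\mu_jw_j\delta_j^2\le\rho^2,\qquad|\delta_j|\le\frac{\rho}{\sqrt W}.
\end{equation}
The change of $\theta$ is $\Delta\theta=\theta^++\mu_0a_0-\sum_\cB\mu_j\delta_ja_j$, and
$\Delta v=V^T\Delta\theta$. The first identity in \eqref{bal} reads
\[
\textstyle E^T\Delta\theta=PH^{-1}r+\sum_{j\in\cI\setminus\cB}\mu_j\delta_je_j .
\]
Its coordinate $j=(i,\pm)$ says that $\pm\Delta v_i=\mu_j\delta_j$. Thus, before the
thresholds are raised, \emph{every} weight $\mu_j$, $j\in\cI$, is multiplied by
$1-\delta_j>0$. Its last $d$ coordinates give
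$\|S^T\Delta v\|=\|PH^{-1}r\|\le\rho$, because $P\preceq H$. Since $\Delta\theta$
involves at most $2N$ cuts, the choice of $S$ yields $\|\Delta v\|^2\le2\rho^2$. Also,
$w_j\ge\sqrt W$ on $\cB$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\textstyle\sum_\cB\mu_j|\delta_j|\le(\sum_\cB\mu_j/w_j)^{1/2}\rho\le\sqrt Z\rho .
\end{equation}
Part a) follows from these bounds.

For b), put $\bar u_j=(\mu_j/w_j)^{1/2}H^{-1/2}u_j$. Then
$\sum_\cI\bar u_j\bar u_j^T\preceq I$ and $W\|\bar u_j\|^2\le\mu_jw_j$. Therefore
\[
\textstyle W\|\sum_\cI\delta_j\bar u_j\bar u_j^T\|_F^2
\le W\sum_\cI\delta_j^2\|\bar u_j\|^2\le\rho^2 .
\]
The steep cut adds a rank-one term of norm at most $\rho_0/\sqrt W$. So the matrix $\Xi$
of Lemma~\ref{pot}b) satisfies $W\|\Xi\|_F^2\le(\rho+\rho_0)^2$, and in particular
$\|\Xi\|\le\frac12$. Raising the thresholds can only increase $L$. With
$z^\circ:=\bar x+Vv$, we conclude that
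\begin{align*}
\Delta\Phi\ge{}&-\sum_k\lambda_k^+\hs_k(z^\circ)+\mu_0\big(w_0-3\sqrt W-\hs_0(z^\circ)\big)\\
&+\sum_\cB\mu_j\delta_j\big(\hs_j(z^\circ)+3\sqrt W\big)-\sum_\cI\mu_j\delta_jw_j
-\rho^2-(\rho+\rho_0)^2 .
\end{align*}
Replace $z^\circ$ by $z$. By \eqref{data} and \eqref{cs}, this costs $1/\Lambda$ per unit
of $\lambda^+$ and $\mu_0$, and at most $\sqrt Z\rho\le\rho^2+Z$ on $\cB$. The two sums
that contain $\delta_j$ then combine to
\[
\textstyle\sum_\cI\mu_j\delta_jh_j=\langle\theta^++\mu_0a_0,\,z-x^b\rangle,
\]
by the definition of $x^b$. The quadratic losses total at most
$4\rho^2+2\rho_0^2\le8\rho_1^2+10\rho_0^2$, and $10\rho_1^2\le\frac12\|U^T\theta^+\|^2$ by
\eqref{data}. Hence
\[
\Delta\Phi\ge\Psi+\mu_0\big(w_0-3\sqrt W-\hs_0(x^b)-1/\Lambda\big)-10\rho_0^2-Z .
\]

Suppose that $\mu_0>0$, and let $\nu=\|u_0\|_{H^{-1}}\ge12$. Then $w_0\ge\nu\sqrt W$ and
$\|U^Ta_0\|\le9\nu$. By \eqref{rej}, \eqref{noise} and \eqref{small},
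\[
\hs_0(x^b)+1/\Lambda\le2\Lambda^2+9\nu(\|U^T\theta^+\|+1)\le\nu\sqrt W/4 .
\]
So the terms that involve $\mu_0$ and $\rho_0$ sum to at least
$W/100-W/250\ge W/200$. Together with \eqref{psi}, this proves \eqref{gain}. Its final
$-1$ is reserved for the error in solving \eqref{lewis}; see Subsection~\ref{secSub}.
\end{proof}

By induction, \eqref{inv} holds throughout. Indeed, coordinates outside $J$ start each
round with $|v_i|\le t/2+1$, and a round moves them by at most $\sqrt W\le t/8$. Damping
takes convex combinations with earlier states, and there are at most $Z$ rounds. Part a)
and Lemma~\ref{damp} also show that $\kappa=W|b|$ is admissible in Procedure~\ref{gap}.

For a block $b$ of rounds, let $(J_b,H_b)$ belong to its starting state and $(J_b',H_b')$
to the state just after it is closed. If $b$ is the largest block closed at its time, we
include in $J'_b$ the indices added in step 2. Put $\chi_b:=\chi(H_b,(H_b')_{J_b})$. The
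work done so far is measured by
\[
\cE:=T+\alpha N\tau+\alpha\!\!\sum_{\text{blocks of iterations}}\!\!\|U^T\Delta_b\theta^+\|^2
+\alpha\!\!\sum_{\text{blocks of rounds}}\!\!\big(\|\Delta_bv\|^2+W\chi_b\big).
\]

\begin{lemma}\label{master}
After step 2 of Procedure~\ref{gap} we always have
\begin{equation}\label{lower}
\Phi-3W|J|\ge c_3\cE-2tB .
\end{equation}
If $f^*\le(\ub+\lb)/2$, then moreover $\cE=O(tB)$, and none of the conditions in step 4
is met.
\end{lemma}

\begin{proof}
A round that accepts no point has $k=N$, or a block with
$\|U^T\Delta_b\theta^+\|^2\ge N$, or a steep cut. In each case the first three terms of
\eqref{gain} sum to at least $\alpha N/4\ge2(Z+1)$. So every round increases $\Phi$ by at
least
\[
\textstyle c_4\big(k+\alpha N+\alpha\sum_b\|U^T\Delta_b\theta^+\|^2\big)-\Lambda^2k_w,
\]
except that an accepting round may fall short by at most $N\le tB$.

Next consider closing a block of rounds, and let $X=W(H_b')^{-1}$. For fixed $J_b'$ and
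$X$, the value $\cL(X)$ is affine in the state. Apply Lemma~\ref{pot}c) to both states
that are averaged, and use the strong concavity of $-\frac12\|v\|^2$. This shows that
Lemma~\ref{damp} applies with $\gamma_b=\frac\alpha2\|\Delta_bv\|^2+\alpha W\chi_b$. With
\eqref{wide} we get $\Phi\ge2c_3\cE-2tB$ for a suitable $c_3$.

When $i$ enters $J$, we have $|v_i|\ge t/4$, and $v$ is a sum of at most $\Lambda$
increments. Hence $\sum_b(\Delta_bv)_i^2\ge t^2/(16\Lambda)$. Summing over $i\in J$ gives
\begin{equation}\label{Jb}
|J|\le64\Lambda^2\cE/t^2 .
\end{equation}
Thus $3W|J|\le192\,\cE/\Lambda\le c_3\cE$, and \eqref{lower} follows.

If $f^*\le(\ub+\lb)/2$, apply Lemma~\ref{pot}d) to the point $x^c$ of Lemma~\ref{mid}.
Together with \eqref{lower}, it gives
\[
\textstyle c_3\cE+\sqrt W\sum_\cB\mu_j\le8tB=8Z^2 .
\]
By \eqref{par} and \eqref{Jb}, we conclude that $T=O(tB)$, $\tau=O(Z/\Lambda)$,
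$|J|=O(Z/\Lambda^7)$ and $\sum_\cB\mu_j=O(Z\sqrt W/\Lambda^6)$.
\end{proof}

\subsection{Solving the subproblems}\label{secSub}
It remains to compute $(w,H)$ and $U$ before each round. At that time
$p=\tO(n^{2/3})$ and $|\cI|\le3Z$.

The system \eqref{lewis} is polynomially conditioned. For $j=(i,\pm)$ we have
$\mu_j\in[t/Z,4t]$ and $W/\|H\|\le w_j^2\le Ww_j/\mu_j$. The upper bound gives
$\mu_j/w_j\ge\mu_j^2/W$, and so bounds $H$ from below. The lower bound, together with
$\sum_\cB\mu_j/w_j\le Z$, gives $\|H\|\le1+4Z+4t\sqrt{\|H\|/W}$. Hence all $w_j$ and all
eigenvalues of $H$ lie between $(n\Lambda)^{-O(1)}$ and $(n\Lambda)^{O(1)}$.

Starting from $w=\mathbf 1$, the contraction in the proof of Lemma~\ref{pot} therefore
reaches relative error $e^{-\Lambda}$ in $2\Lambda$ iterations. The cost is
$\tO(p^\omega)$. We use this approximate $w$, and the matrix $H$ that it defines through
the first equation of \eqref{lewis}. The identity in \eqref{bal} then remains exact. The
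inequalities in the proof of Lemma~\ref{one} change by factors $1+O(e^{-\Lambda})$, for
which their constants leave room. The first-order terms change by
$e^{-\Lambda}(n\Lambda)^{O(1)}\le1$, which \eqref{gain} allows for.

Recomputing $U$ in each round would be too expensive, so we update it in low rank. We keep
$U=\sqrt{40}\,ER$, where $RR^T$ approximates $H^{-1}$ within a factor $e^{j/(2\Lambda)}$
and $j$ is the number of current blocks of rounds. This implies the second line of
\eqref{data}.

Let $b$ be the largest block just closed, and let $R_b$ and $U_b$ be the matrices stored at
its start. Extend $H_b$ and $R_b$ by the identity on the new labels, obtaining $\bar H$ and
$\bar R$. Call an eigenvalue of $A:=\bar H^{-1/2}H_b'\bar H^{-1/2}$ an \emph{outlier} if its
logarithm exceeds $1/(4\Lambda)$ in absolute value. The principal submatrix of $A$ on the old
labels has $O(\Lambda^2\chi_b)$ outliers, by the definition of $\chi_b$. By Cauchy
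interlacing, $A$ has
\[
o_b=O(\Lambda^2\chi_b+|J_b'\setminus J_b|)
\]
outliers. Let $D$ equal $A^{-1/2}$ on their eigenspaces and the identity on the orthogonal
complement, and set
\[
R=\bar H^{-1/2}D\bar H^{1/2}\bar R .
\]
Since $D^2$ approximates $A^{-1}$ within a factor $e^{1/(4\Lambda)}$, the matrix $R$ has the
required accuracy. Since $R-\bar R$ has rank $o_b$, we obtain $U$ from $U_b$ in
$O(np(o_b+1))$ operations.

A symmetric $p\times p$ matrix can be diagonalized with relative backward error $\delta$ in
$O(p^\omega\log p+p^2\,{\rm polylog}(p/\delta))$ operations \cite{Sob}. Our matrices are
polynomially conditioned, so the error from $\delta=e^{-\Lambda}$ fits in the remaining
factor $e^{1/(4\Lambda)}$.

\begin{lemma}\label{cost}
If $f^*\le(\ub+\lb)/2$, then Procedure~\ref{gap} makes $\tO(n^{7/3}+n^\omega)$ operations.
\end{lemma}

\begin{proof}
By Lemma~\ref{master}, $\cE=\tO(n^{4/3})$. Step 0 and the maintenance of $F$ cost
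$\tO(n^\omega)$. Apart from the requests to Lemma~\ref{sample}, an iteration costs $\tO(n)$.
The requests of both kinds cost $\tO(n(\cE+ZW))=\tO(n^{7/3})$ in total.

Each round needs $\tO(np+p^\omega)$ further operations. These cover the vectors $u_j$ of new
bundle members, the values $v_i$ for $i\in J$, the point $x^b$, step 4, the preprocessing of
$U$, and the $p\times p$ linear algebra. Over $Z$ rounds they amount to
$\tO(n^{7/3}+n^{2(1+\omega)/3})$, and $2(1+\omega)/3\le\omega$. Extending the stored $u_j$
as $J$ grows costs $O(nZ^2)$ in total.

Finally, $\sum_b\chi_b\le\cE/(\alpha W)=\tO(Z)$, and each index enters $J$ during at most
$\Lambda$ blocks. So $\sum_bo_b=\tO(Z)$, and the updates of $U$ cost
$\tO(npZ)=\tO(n^{7/3})$.
\end{proof}

\subsection{Restoring the frame}
We can now complete the analysis of a phase.

{\em Proof of Proposition~\ref{phase}.}
The abort rules enforce the operation count, and they limit the number of oracle calls to
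$2q(\Lambda tB+N+Z+1)=\tO(n^{4/3})$. Part a) follows from Lemmas~\ref{master} and
\ref{cost}. For part b), suppose that $x^+$ is accepted. Then $f(x^+)\le\ell$, and by
\eqref{wide}, w.h.p.\ at most $n\Lambda^8$ iterations are selected. We must verify
\eqref{F1} and \eqref{F2} for the output.

For \eqref{F1}, put $A_k=\Lambda^{-5}a_ka_k^T$ for each wide iteration, and
$\bar A=\pi\sum_kA_k$. Note that $A_k\preceq G_0/\Lambda$. We use the following fact from
\cite[Section 2.2]{Tropp}. If $X_k$ are adapted symmetric matrices and $V_k$ are predictable
with $\log\mathbb E_{k-1}e^{X_k}\preceq V_k$, then $\tr\exp\sum_k(X_k-V_k)$ is a
supermartingale. For $0\preceq X\preceq I$ we have
$\log\mathbb Ee^{\pm X}\preceq(e^{\pm1}-1)\mathbb EX$. Apply this to the matrices
$\Lambda G_0^{-1/2}A_kG_0^{-1/2}$, multiplied by the indicators of insertion or of selection.
The maximal inequality for supermartingales gives, w.h.p.,
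\[
\textstyle\sum_{\rm inserted}A_k\preceq2\bar A+G_0,\qquad
\sum_{\rm selected}A_k\succeq\frac12\bar A-G_0 .
\]
Hence $G\preceq6(G_0+\sum_{\rm selected}A_k)$. The matrix $Y_+$ of the output thus satisfies
\[
Y_+^TY_+=\frac1{16}Y^TY+\sum_{\rm selected}a_ka_k^T
\succeq\frac{\Lambda^4}{16}\Big(G_0+\sum_{\rm selected}A_k\Big)
\succeq\frac{\Lambda^4}{96}G\succeq2qG .
\]
Together with \eqref{acc}, this proves \eqref{F1}.

For \eqref{F2}, let $x$ be $x^+$ or $x^*$. Both points satisfy all cuts, because
$f^*\le f(x^+)\le\ell$. In particular, the old functions contribute
$\sum_is_i(x)/4\le B/2$. Lemma~\ref{pot}d) and \eqref{lower} give
\[
\textstyle\sum_k\lambda_k\sigma_k(x)\le8tB+\frac18\sum_k\lambda_k=O(\Lambda tB).
\]
By Lemma~\ref{damp}, applied to iterations and to rounds, every $\lambda_k$ is at least
$\eta/4$. The selection is independent of the run, and hence of $x^+$. Therefore
\[
\textstyle\mathbb E\sum_{\rm selected}\big(\sigma_k(x^+)+\sigma_k(x^*)\big)
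=O(\pi\Lambda tB)=O(B/\Lambda^2).
\]
By Markov's inequality, this sum is at most $B/2$ except with probability
$O(\Lambda^{-2})$. This proves \eqref{F2}.
\endproof

\section{Generalization to piecewise linear functions and general polytopes}\label{secExt}
We now remove the normalization of Section~1. In both cases one extra variable suffices.

\begin{corollary}
Each of the following tasks can be done with probability at least $9/10$, using
$\tO(n^{4/3})$ oracle calls and $\tO(n^{7/3}+n^\omega)$ operations.
\begin{itemize}
\item[a)] Let $g$ be the maximum of at most $M$ affine functions, with an oracle that returns
a piece active at the query point. Given $R$ and a bound $\Gamma$ on $|g(x)-g(0)|$ over
$[-R,R]^n$, minimize $g$ over that box within $\epsilon\Gamma$.
\item[b)] Let $Q$ be a polytope defined by at most $M$ inequalities, with an oracle that
returns a violated one. Suppose that $Q$ contains the ball of radius $r$ and lies in the ball
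of radius $R$, both centered at the origin. Find $x\in Q$ that minimizes
$\langle c,x\rangle$ within $\epsilon\|c\|R$. Here $\tO$ hides a power of
$\log(nMR/(r\epsilon))$.
\end{itemize}
\end{corollary}

\begin{proof}
For a), minimize $\xi$ over the points $(y,\xi)\in[-1,1]^{n+1}$ with
$g(Ry)\le g(0)+2\Gamma\xi$. This polytope contains the cube of half-width $\frac14$ centered
at $(0,\frac34)$. One call to the oracle of $g$ separates it.

For b), let $\varsigma=1+(1+\xi)\sqrt nR/r$. Consider the points $(y,\xi)\in[-1,1]^{n+1}$
with $Ry\in\varsigma Q$. These constraints are linear in $(y,\xi)$, and a call at
$Ry/\varsigma$ separates them. They hold on the whole cube of half-width $\frac14$ centered at
$(0,\frac12)$. Minimize $\langle c,Ry\rangle+\|c\|R(\varsigma-1)$. At any feasible point this
value is at least $\langle c,Ry/\varsigma\rangle$, and $Ry/\varsigma\in Q$. Taking
$\varsigma=1$ shows that the two problems have the same optimal value. Normalizing the
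objective changes $\epsilon$ by a factor polynomial in $n$ and $R/r$. In both cases
Theorem~\ref{main} applies.
\end{proof}

\section{Concluding remarks}
We have shown that a level method can solve black-box linear programs, and minimize piecewise
linear convex functions, to high accuracy in $\tO(n^{7/3})$ operations. The full metric is
recomputed only $O(\log(1/\epsilon))$ times. Between these recomputations, the method works
with sampled perceptron steps and a bundle of $\tO(n^{2/3})$ cuts.

The exponent $7/3$ balances about $nt$ iterations of cost $n$ against about $n/t$ rounds of
cost $n^2/t$. A further level of sketching inside the bundle might lower it toward $\omega$,
but we have not proved this. We also leave open whether the same operation count is possible
with $\tO(n)$ oracle calls, or for general convex functions. In the latter case the union
bounds over the cuts, on which all our sketches rely, are no longer available.

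\end{document}
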